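# Theta-graph diffeomorphisms of aspherical manifolds and mapping tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed oriented smooth 4-manifold that is aspherical or fibres over the circle. We prove that the group of mapping classes of $X$ homotopic to the identity has abelianization of infinite rank, both smoothly and topologically. In dimension $d\ge5$, the same hypotheses imply that $\pi_{d-4}\mathrm{Homeo}(X)\otimes\mathbb Q$ is infinite-dimensional. The proof uses a topological version of Watanabe's theta invariant.

## 1. Introduction

Write $\mathrm{Diff}_0(X)$ and $\mathrm{Homeo}_0(X)$ for the groups of automorphisms homotopic to the identity.

### Previous results

Watanabe [W] proved that the abelianization of $\pi_0\mathrm{Diff}_0(\Sigma(2,3,5)\times S^1)$ has infinite rank. His classes come from surgery on theta graphs. His invariant uses a smooth structure, a framing and an acyclic $SU(2)$ local system, and he left open whether the classes are topologically nontrivial. The strongest related results that I know for closed manifolds are these.

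* Budney and Gabai treated $S^1\times S^3$ [BG1]. They later proved infinite generation of $\pi_{d-4}\mathrm{Diff}_0$ and $\pi_{d-4}\mathrm{Homeo}_0$ for closed real hyperbolic $d$-manifolds, $d\ge4$ [BG2].
* Niu [N] proved that both abelianizations have infinite rank for closed oriented 4-manifolds of strictly negative curvature.
* Lin, Xie and Zhang [LXZ], extending work of Igusa and Singh, found abelian subgroups of infinite rank in the smooth and topological mapping class groups of $M\times S^1$, for oriented 3-manifolds $M$ with infinite fundamental group.

For manifolds with boundary, see [BG1, BG2, LXZ] and Cha [C].

### New results

Throughout, $X$ is a closed connected oriented smooth manifold of dimension $d\ge4$, of one of two types.

* **Type A.** $X$ is aspherical. Put $\Gamma=\pi_1X$ and choose any $t\ne1$ in $\Gamma$. Let $\mathcal T(X)=\pi_0\mathrm{Homeo}_0(X)$.
* **Type B.** $X$ has a connected infinite cyclic cover with finite-dimensional rational homology. Let $\Gamma=\langle t\rangle$ be its deck group. Let $\mathcal T(X)\le\pi_0\mathrm{Homeo}(X)$ consist of the classes acting trivially on $H_*(X;\mathbb Q)$.

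Type B includes all mapping tori and all rational homology $S^1\times S^3$'s. Fix an embedded tube $\mathcal N\cong S^1\times D^{d-1}$ in $X$ whose core represents $t$.

**Theorem 1.** *Let $d=4$. Every subgroup $H\le\mathcal T(X)$ containing the image of $\pi_0\mathrm{Diff}_\partial(\mathcal N)$ satisfies $\dim H_1(H;\mathbb Q)=\infty$. In particular, the abelianizations of $\pi_0\mathrm{Diff}_0(X)$ and $\pi_0\mathrm{Homeo}_0(X)$ have infinite rank.*

Thus homotopy fails to imply isotopy on every closed orientable aspherical smooth 4-manifold. There is no hypothesis on curvature or on the fundamental group.

**Theorem 2.** *Let $d\ge5$. The map $\pi_{d-4}\mathrm{Diff}_\partial(\mathcal N)\otimes\mathbb Q\to\pi_{d-4}\mathrm{Homeo}(X)\otimes\mathbb Q$ has infinite-dimensional image.*

The classes we detect are theta-graph classes $\theta(n)\in\pi_{d-4}\mathrm{Diff}_\partial(\mathcal N)$, indexed by $n\in\mathbb Z^3$. For manifolds like Watanabe's we get an explicit homomorphism.

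**Theorem 3.** *Let $X=M\times S^1$, regarded as type B, where $M$ is any rational homology 3-sphere. Put $x_3=(x_1x_2)^{-1}$. There is a homomorphism $Z_\Theta\colon\mathcal T(X)\to\mathbb Q(x_1,x_2)$ with*
$$Z_\Theta(\theta(n))=\pm6\big(\det(x_j^{n_i})+\det(x_j^{-n_i})\big).$$
*The classes $\theta(0,1,p)$, $p\ge3$, are linearly independent in $H_1(\mathcal T(X);\mathbb Q)$.*

This answers Watanabe's question; see the remark at the end of §6.

**Corollary 4.**

1. *Let $d=4$. If $X$ is aspherical with finite $\mathrm{Out}(\pi_1X)$, or is a rational homology $S^1\times S^3$, then $\pi_0\mathrm{Diff}(X)$ and $\pi_0\mathrm{Homeo}(X)$ are not finitely generated.*
2. *Let $X'$ be a compact oriented aspherical smooth 4-manifold with nonempty boundary and $\pi_1X'\neq1$. In either category, its group of mapping classes homotopic to the identity rel boundary has abelianization of infinite rank.*

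### Method and credit

We integrate the cube of an equivariant propagator, following Kontsevich, Marché, Lescop [L] and Watanabe. The coefficients $\mathbb Q(t)$ in type B are Lescop's. The evaluation follows the cut-and-paste method of Kuperberg and Thurston [KT].

In type A there is no closed propagator with group ring coefficients, so we add a correction term. Its obstruction is a collection of intersection numbers, which we express as traces in the spirit of Geoghegan and Nicas [GN]. We then show that the obstruction vanishes by reducing modulo primes. This use of Frobenius is modelled on Zalesskii [Z] and Bass [Ba].

## 2. Propagators for topological bundles

### Forms

All spaces are metrizable, and coefficients are rational unless indicated. For a local system $L$ on $Y$, take Sullivan's polynomial forms on singular simplices with values in $L$. Identify two forms if they agree on all simplices subordinate to some open cover. Call the resulting complex $(A^*(Y;L),\delta)$. We use the following standard facts ([S], [H], [Br, §I.6]).

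* These forms are natural for continuous maps, have a graded commutative product, and compute singular cohomology with its products.
* They form a sheaf on $Y$.
* Restriction to any subspace $Y'$ is surjective, and its kernel computes $H^*(Y,Y';L)$.

We write $\int$ for evaluation of a closed form on a homology class.

### Bundles

Let $\bar X\to X$ be the $\Gamma$-cover. Put $V=\mathbb Q\Gamma$ in type A and $V=\mathbb Q(t)$ in type B. The group $\Gamma^2$ acts on $V$ by $(a,b)v=bva^{-1}$.

Let $G$ be the group of $\Gamma$-equivariant homeomorphisms of $\bar X$ that cover representatives of classes in $\mathcal T(X)$. It is a covering group of its image in $\mathrm{Homeo}(X)$, with kernel the centre of $\Gamma$. The centre has finite rank, since $\Gamma$ has finite cohomological dimension. Consequently:

* $\pi_kG\to\pi_k\mathrm{Homeo}(X)$ is injective for $k\ge1$;
* $\pi_0G\to\mathcal T(X)$ is onto, with abelian kernel of finite rank.

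Every self-map of $\mathcal N$ fixing the boundary is homotopic to the identity rel boundary, because $\mathcal N$ is aspherical and $\pi_1\partial\mathcal N=\pi_1\mathcal N$. So $\mathrm{Diff}_\partial(\mathcal N)$ lifts canonically to $G$.

A *bundle* will mean an $X$-bundle $E\to K$ with structure group $G$, over a compact oriented manifold. It has a $\Gamma$-cover $\bar E$, so $V$ defines a local system on $P=E\times_KE$. Near the diagonal $\Delta\cong E$, the element $1\in V$ defines a section $c$.

A *Thom form* is $u=\hat u\,c\in A^d(P;V)$, where $\hat u$ is a closed rational form that vanishes on $P\setminus\Delta$ and represents the Thom class in $H^d(P,P\setminus\Delta)$. Two Thom forms differ by the differential of a form supported on $\Delta$. Hence a Thom form given on an open subset of $P$, or over $\partial K$, extends. Fix a Thom form $u_X$ on $X\times X$.

In type A, choose a map $q\colon E\to X$ covered by an equivariant map $\bar E\to\bar X$. Such maps exist and extend from $\partial E$, since $\bar X$ is contractible. Write $q$ also for the induced map $P\to X\times X$, and put $u_0=q^*u_X$. In type B put $u_0=0$.

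A *propagator* consists of these choices and a form $\omega\in A^{d-1}(P;V)$ with
$$\delta\omega=u-u_0 .$$

**Lemma 2.1.** *Propagators exist. If $K$ is connected with nonempty boundary, every propagator over $\partial K$ extends over $K$.*

*Proof.* In type B we have $H_*(X;\mathbb Q(t))=0$. The Künneth formula gives $H^*(X\times X;V)=0$, so all obstruction groups vanish.

In type A, Poincaré duality gives
$$H^j(X\times X;V)\cong H_{2d-j}(\bar X^2/\Gamma)\cong H_{2d-j}(X),$$
which is zero for $j<d$. For connected $K$, the Serre spectral sequence shows that $H^d(P;V)$ injects into the cohomology of a fibre. There $[u]=[u_0]$, since $q$ is equivariantly homotopic to the identity. The same spectral sequence gives $H^d(P,\partial P;V)=0$ when $\partial K\ne\emptyset$. ∎

### Behaviour near the diagonal

Near $\Delta$, the form $\omega$ is closed modulo $c$. It therefore defines a class in $H^{d-1}(E;V/\mathbb Qc)$. For closed $K$ this class is independent of the propagator, by Lemma 2.1 applied to $K\times I$.

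Consider $K=\mathrm{pt}$. In type A we may take $\omega=0$, and we put $V_0=\mathbb Qc$. In type B the system $V$ is constant near $\Delta$, and the class lies in $H^{d-1}(X)\otimes V/\mathbb Qc$. We choose a finite-dimensional subspace $V_0\ni1$ modulo which it vanishes.

Put $\bar V=V/V_0$. Every bundle with a propagator now has a class
$$\alpha\in H^{d-1}(E;\bar V)$$
that vanishes on each fibre.

Call $\omega$ *normalized* if it is $V_0$-valued near $\Delta$. If $\alpha=0$, we can normalize $\omega$. Indeed, $\omega$ mod $V_0$ then has a primitive near $\Delta$; lift this to $V$, extend it to $P$, and subtract its differential. In type B, fix a normalized $\omega_X$ on $X\times X$ with $\delta\omega_X=u_X$.

The group $G$ acts trivially on $H^*(X;\bar V)$. If $d=4$ and $K$ is connected, the leading term of $\alpha$ in the Serre spectral sequence is therefore a homomorphism $\pi_1K\to H^2(X;\bar V)$. By naturality, its value on a loop depends only on the monodromy. Taking $K$ to be a pair of pants shows that this defines a homomorphism
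$$a\colon\pi_0G\to H^2(X;\bar V).\tag{1}$$

## 3. Trilinear forms and the correction term

### 3.1 Admissible forms

Here *graded symmetric* means symmetric when $d$ is odd and alternating when $d$ is even. We use trilinear forms $F\colon V^{\otimes3}\to\mathbb Q$ such that
$$F\text{ is graded symmetric and }\Gamma^2\text{-invariant},\qquad F(1,V_0,V)=0.\tag{2}$$
In type B, call every such form *admissible*.

In type A we use a smaller class. A *weight* is a function $\chi\colon\mathbb Q\cap(0,1)\to\mathbb Q$ with
$$\chi(1-r)=(-1)^{d-1}\chi(r),\qquad \sum_{0<j<m,\ (j,m)=1}\chi(j/m)=0\quad\text{for all }m\ge2.\tag{3}$$
A weight determines a unique graded symmetric function $\chi(r_1,r_2,r_3)$ on $\mathbb Q^3$ that is invariant under invertible affine maps of $\mathbb Q$, vanishes when two arguments agree, and satisfies $\chi(0,1,r)=\chi(r)$ for $0<r<1$.

For $g_1,g_2,g_3\in\Gamma$, set
$$F_\chi(g_1,g_2,g_3)=\begin{cases}\chi(n_1,n_2,n_3)&\text{if }g_j=gs^{n_j}\text{ for some }g,s\in\Gamma,\ s\neq1,\ n_j\in\mathbb Z,\\0&\text{otherwise.}\end{cases}$$
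This is well defined because $\Gamma$ is torsion-free and $\chi$ is affine invariant. It satisfies (2). The *admissible* forms in type A are the $F_\chi$.

For $n\in\mathbb Z^3$ put
$$F[n]=F(t^{n_1},t^{n_2},t^{n_3})+F(t^{-n_1},t^{-n_2},t^{-n_3}).$$

**Lemma 3.1.** *The functions $n\mapsto F[n]$, for admissible $F$, form an infinite-dimensional vector space.*

*Proof.* In type A we have $F_\chi[n]=2\chi(n_1,n_2,n_3)$. For each prime $m\ge5$ there is a nonzero weight supported on the fractions with denominator $m$.

In type B, the admissible forms are the linear functionals on the quotient $\mathcal A$ of $V^{\otimes3}$ by the relations in (2). We show that the elements
$$[n]=t^{n_1}\otimes t^{n_2}\otimes t^{n_3}+t^{-n_1}\otimes t^{-n_2}\otimes t^{-n_3}$$
span an infinite-dimensional subspace of $\mathcal A$. Send $f_1\otimes f_2\otimes f_3$ to the function
$$\sum_{\pi\in\mathfrak S_3}\mathrm{sgn}(\pi)^{d-1}f_1(x_{\pi1})f_2(x_{\pi2})f_3(x_{\pi3})$$
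on the complex torus $x_1x_2x_3=1$. This respects graded symmetry and invariance.

Choose a point of the torus whose first two coordinates are algebraically independent. All these functions are regular there, so we can take their $k$-jets. The jet space has complex dimension $\binom{k+2}2$. For fixed $v$, the jet of the image of $1\otimes v\otimes f$ depends linearly on the $k$-jets of $f$ at three points. So the image of $1\otimes V_0\otimes V$ lies in a complex subspace of dimension at most $3(k+1)\dim V_0$.

The images of the $[n]$ span the whole jet space over $\mathbb C$. To see this, note that our point has twelve distinct images under permutations and simultaneous inversion of coordinates. Choose a Laurent polynomial with a prescribed jet at our point and zero jets at the other eleven. Its signed symmetrization has the prescribed jet and is a combination of images of the $[n]$.

Thus the $[n]$ span a subspace of dimension at least $\binom{k+2}2-3(k+1)\dim V_0$, for every $k$. ∎

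### 3.2 The correction term

For the rest of §3, $X$ has type A. Let $\nu$ be an open tubular neighbourhood of the diagonal in $X\times X$. Its preimage in $\bar X^2$ is a disjoint union of neighbourhoods $\nu_g$ of the submanifolds $\Delta_g=\{(x,gx)\}$. Over $\nu_g$, the section $c$ is $g\in V$.

Let $V^{(2)}$ be the quotient of $V\otimes V$ by the elements $g\otimes g$ and $g\otimes h-(-1)^{d-1}h\otimes g$, for $g,h\in\Gamma$.

**Proposition 3.2.** *For every admissible $F$ there is $\mu\in A^{d-1}(X\times X;(V^{(2)})^*)$ with*
$$\delta\mu=F(u_X,\cdot,\cdot),\qquad \mu(c,\cdot)=0\ \text{ on }\nu.\tag{4}$$

We reduce this to a statement about intersection numbers. Fix $g\neq1$, and let its centralizer $Z$ act diagonally on $\bar X^2$. If $h\in Z$ satisfies $h^b=g^a$ with $b\ne0$, put $\ell(h)=a/b$. Since $\Gamma$ is torsion-free, $\ell(h)$ is defined exactly when $\langle g,h\rangle$ is cyclic. It equals $0$ only for $h=1$, and $1$ only for $h=g$.

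For
$$\xi\in H_d\big(\bar X^2/Z,\ (\nu_1\cup\nu_g)/Z;\ \mathbb Z\big)$$
and $r\in\mathbb Q\setminus\{0,1\}$, let $k_r(\xi)$ be the intersection number of $\xi$ with $\big(\bigcup_{\ell(h)=r}\Delta_h\big)/Z$. Only finitely many of these numbers are nonzero.

**Proposition 3.3.** *The number $k_r(\xi)$ vanishes unless $0<r<1$. In that range it depends only on the reduced denominator of $r$.*

*Proof of Proposition 3.2.* The forms with values in $(V^{(2)})^*$ that satisfy the second condition in (4) compute the dual of the homology of
$$C_*(X\times X;V^{(2)})\big/C_*(\nu;c\cdot V).$$
The form $F(u_X,\cdot,\cdot)$ is a closed form of this kind. We must show that it vanishes on $H_d$.

The displayed complex is the complex of coinvariants of
$$\bigoplus_{g\ne h}C_*(\bar X^2,\nu_g\cup\nu_h)$$
under $\Gamma^2$ and the signed interchange of $g$ and $h$. The stabilizer in $\Gamma^2$ of a pair $(1,g)$ is the diagonal copy of $Z$. So $H_d$ is spanned by classes $\xi$ as above, for varying $g$. For $F=F_\chi$, the value on $\xi$ is
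$$\pm\sum_{r\ne0,1}\chi(0,1,r)\,k_r(\xi).$$
This vanishes by Proposition 3.3 and (3). ∎

### 3.3 Proof of Proposition 3.3

**Step 1: intersection numbers are traces.** Triangulate $X$ finely, order its vertices, and lift these data to $\bar X$. The integral simplicial chain complex $C$ of $\bar X$ is free over $\mathbb ZZ$. Choose one simplex from each $Z$-orbit as a basis. Call a $\mathbb ZZ$-linear operator on $C$ *finite* if it kills all but finitely many basis elements.

Give $\bar X^2$ the cells $\sigma^*\times\tau$, where $\sigma,\tau$ are simplices and $\sigma^*$ is the cell dual to $\sigma$. Associate to this cell the operator that sends $\sigma$ to $\tau$ and kills the other orbits. With suitable orientations, chain-level Poincaré duality identifies the cellular $(d+j)$-chains of $\bar X^2/Z$ with the finite operators of degree $j$. The boundary becomes the graded commutator $[\partial,\cdot\,]$.

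The cell $\sigma^*\times\tau$ meets $\Delta_h$ exactly when $h\sigma$ is a face of $\tau$. Thus the $(d-1)$-skeleton misses every $\Delta_h$. A $d$-cell meets $\Delta_h$ only if $\tau=h\sigma$, and then it does so once, transversally. Up to one global sign, the sign of this intersection is $(-1)^{\dim\sigma}$; this is forced by its vanishing on boundaries.

Let $x$ be a formal variable. For $h\in Z$, put $\lambda(h)=x^{\ell(h)}$ if $\ell(h)$ is defined, and $\lambda(h)=0$ otherwise. Then $\lambda$ is conjugation invariant, and
$$\lambda(gh)=x\lambda(h),\qquad\lambda(h^p)=\lambda(h)^p\quad(p\ge1).\tag{5}$$
Extend $\lambda$ linearly. For a finite operator $N$ of degree zero, put
$$\operatorname{str}N=\sum_\sigma(-1)^{\dim\sigma}\lambda(N_{\sigma\sigma}),$$
summing over the basis. If the cellular chain $N$ represents $\xi$, then for $r\ne0,1$ the coefficient of $x^r$ in $\operatorname{str}N$ is $k_r(\xi)$, up to the global sign.

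**Step 2: a representative of $\xi$.** Put $W=\bar X/Z$. Projection to the first factor gives homotopy equivalences $\nu_1/Z\to W$ and $\nu_g/Z\to W$. Since this projection is defined on all of $\bar X^2/Z$, the boundary of $\xi$ has the form $(-w,w)$ with $w\in H_{d-1}(W;\mathbb Z)$.

Choose a compactly supported integral simplicial 1-cocycle $\psi$ on $W$ that is Poincaré dual to $w$. Write $\psi$ also for the induced homomorphism $Z\to\mathbb Z$. Let $\tilde\psi$ be an integer-valued primitive of $\psi$ on the vertices of $\bar X$. Define
$$\nabla[v_0,\dots,v_j]=\tilde\psi(v_0)[v_0,\dots,v_j],\qquad A=[\nabla,\partial].$$
Then
$$A[v_0,\dots,v_j]=\psi(v_0v_1)[v_1,\dots,v_j].$$
So $A$ is a finite operator of degree $-1$ with $[\partial,A]=0$.

As a cellular cycle, $A$ lies in $\nu_1/Z$, because the triangulation is fine. Its first projection is, up to sign, the dual cycle $\sum_e\psi(e)e^*$. After changing the sign of $\psi$ if necessary, $A$ therefore represents $w$ in $\nu_1/Z$, and $gA$ represents $w$ in $\nu_g/Z$. Hence $\xi$ has a cellular representative $N$ with
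$$[\partial,N]=(g-1)A.$$
Put $k(x)=\operatorname{str}N$ and $L=k(x)/(x-1)$.

**Step 3: an identity modulo each prime $p$.** Extend scalars to $R=\mathbb F_pZ[(g-1)^{-1}]$, which makes sense because $g$ is central in $Z$. The complex $C$ is a free resolution of $\mathbb Z$, so multiplication by $g-1$ is null-homotopic. Thus $R\otimes_{\mathbb ZZ}C$ has a contraction $s$.

Let $D$ be the derivation of $R$ with $Dh=\psi(h)h$ for $h\in Z$. The operator $\nabla$ extends by the rule $\nabla(rv)=D(r)v+r\nabla v$. Fermat's little theorem gives $D^p=D$ and $\nabla^p=\nabla$.

By (5), $\lambda$ extends to $R$, with values in
$$\mathbb F_p[\,x^r:r\in\mathbb Q,\ r\psi(g)\in\mathbb Z\,][(x-1)^{-1}].$$
On this ring put $Dx^r=r\psi(g)x^r$, so that $\lambda D=D\lambda$. For finite operators $M,M'$ of degree zero over $R$, the operator $[\nabla,M]$ is $R$-linear and finite, and
$$\operatorname{str}[M,M']=0,\qquad\operatorname{str}[\nabla,M]=D\operatorname{str}M,\qquad\operatorname{str}(M^p)=(\operatorname{str}M)^p.\tag{6}$$
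The first two identities are immediate from the matrix entries. For the third, recall that the $p$-th power map of an $\mathbb F_p$-algebra is additive modulo commutators. It therefore suffices to check matrices with a single entry $h(g-1)^{-j}$, where it follows from (5).

Now take $M=(g-1)^{-1}N$, so that $\operatorname{str}M=L$ and $[\partial,\nabla+M]=0$. Jacobson's formula [J, §V.7] gives
$$\Phi:=(\nabla+M)^p-(\nabla+M)=M^p+(\operatorname{ad}\nabla)^{p-1}M-M+\Xi,$$
where $\Xi$ is a sum of iterated commutators in $\nabla$ and $M$, each involving $M$ at least twice. In particular, $\Phi$ is $R$-linear and finite. The first two identities in (6) give $\operatorname{str}\Xi=0$.

Since $\Phi$ commutes with $\partial$, we have $\Phi=[\partial,s\Phi]$. The operator $s\Phi$ is finite, and $\partial$ has finitely many nonzero entries in each row and column. Hence $\operatorname{str}\Phi=0$. By (6), this says that
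$$L^p+D^{p-1}L=L\pmod p.\tag{7}$$

**Step 4: comparison of coefficients.** Let $\frac1m\mathbb Z$ be the group generated by $1$ and the exponents of $k(x)$. Put $y=x^{1/m}$ and expand
$$L=\sum_nL_ny^n\in\mathbb Z((y)).$$
The coefficient of $y^n$ in $k$ is $L_{n-m}-L_n$. So for large $n$, the sequence $L_n$ agrees with an $m$-periodic sequence $L_n^\infty$. Also $L_n=0$ for $n\ll0$.

We have $Dy^n=(\psi(g)/m)\,n\,y^n$, and $\psi(g)/m$ is an integer. The coefficient of $y^{pn}$ in (7) therefore gives
$$L_n\equiv L_{pn}\pmod p.$$
For $n<0$, taking $p$ large gives $L_n=0$. For $n>0$ and $j$ prime to $m$, take large primes $p\equiv j\pmod m$, using Dirichlet's theorem. This gives $L_n=L^\infty_{jn}$. Thus, for $n>0$, the number $L_n$ depends only on $\gcd(n,m)$.

It follows that $L_{n-m}-L_n$ vanishes for $n<0$ and for $n>m$. For $0<n<m$ it depends only on $\gcd(n,m)$. This proves the proposition. ∎

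## 4. The invariant

Return to either type, and fix an admissible $F$. In type A choose $\mu$ as in (4) and pull it back by $q$. In type B put $\mu=0$. For a propagator $\omega$ define
$$\Psi=F(\omega,\omega,\omega)+3\mu(\omega,\omega)\in A^{3d-3}(P;\mathbb Q).$$
Both $F$ and $\mu$ are symmetric on forms of degree $d-1$. By (4) we have $\mu(u,\cdot)=\mu(u_0,\cdot)=0$. Therefore
$$\delta\Psi=3F(u-u_0,\omega,\omega)+3F(u_0,\omega,\omega)=3\,\hat u\wedge F(c,\omega,\omega).\tag{8}$$
If $\omega$ is normalized, this vanishes by (2). If in addition $K$ is closed of dimension $d-3$, put
$$z_F(E,\omega)=\int_P\Psi .$$

**Lemma 4.1.** *Let $K$ be connected of dimension $d-2$, with nonempty boundary. Let $\omega$ be a normalized propagator over $\partial K$. Then $z_F(\partial E,\omega)=0$ in each of the following cases.*

*(a) The restriction $H^{d-1}(E;\bar V)\to H^{d-1}(\partial E;\bar V)$ is injective.*

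*(b) $d=4$, and $\int_XF(c,s,s')=0$ for all $s,s'$ in the span $\mathcal S$ of the image of the monodromy group under (1).*

*Proof.* Extend $\omega$ by Lemma 2.1. Its reduction modulo $V_0$ defines a relative class $\tilde\alpha\in H^{d-1}(E,\partial E;\bar V)$ lifting $\alpha$. By (8), Stokes' theorem and the defining property of the Thom class,
$$z_F(\partial E,\omega)=\pm3\int_{(E,\partial E)}F(c,\tilde\alpha,\tilde\alpha).$$
In case (a) we have $\alpha=0$, so this product vanishes.

In case (b), the leading term of $\tilde\alpha$ in the Serre spectral sequence lies in $H^1(K,\partial K)\otimes H^2(X;\bar V)$. Since $K$ is a surface, the product is computed from this term using the cup products on $K$ and $X$. The cup product on $H^1(K,\partial K)$ factors through its image $I\subset H^1(K)$. By the definition of (1), the leading term maps into $I\otimes\mathcal S$. The product therefore vanishes. ∎

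Taking $K$ to be a disc shows that $z_F$ vanishes on a trivial bundle over $S^{d-3}$, for every normalized propagator.

## 5. Theta-graph surgery

### 5.1 The two models

We describe versions of Watanabe's two Borromean surgeries by moving arcs, as in the barbell construction of [BG1]. Put
$$S=S^{d-3},\qquad(\Sigma_1,p_1)=(\mathrm{pt},1),\qquad(\Sigma_2,p_2)=(S,d-2),$$
$$U_i=(S^{p_i}\times D^{d-p_i})\ \natural\ (S^1\times D^{d-1})\ \natural\ (S^{d-2}\times D^2).$$
The three sphere factors are the *cores* of $U_i$. Cancel the last summand by a $(d-1)$-handle to obtain $U_i^+\simeq S^{p_i}\vee S^1$. The cocore of this handle is a framed arc $\gamma$, with exterior $U_i$.

Consider a smooth $\Sigma_i$-family of framed arcs in $U_i^+$ that agree with $\gamma$ near their ends. For $i=2$, require the framed arc at the base point of $S$ to be $\gamma$. Let $Y_i^1\subset\Sigma_i\times U_i^+$ be the exterior of the family, and put $Y_i^0=\Sigma_i\times U_i$. The framing identifies their boundaries, giving a closed oriented manifold
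$$T_i=Y_i^1\cup_\partial(-Y_i^0).$$

**Lemma 5.1.** *The families can be chosen so that the following hold.*

*(a) The restriction $H^*(T_i)\to H^*(Y_i^0)$ is onto. A cycle in the common boundary bounds in $Y_i^0$ if and only if it bounds in $Y_i^1$.*

*(b) Suppose $\xi_1,\xi_2,\xi_3\in H^*(T_i)$ restrict on $Y_i^0$ to pullbacks of positive-degree classes on $U_i$. Then $\int_{T_i}\xi_1\xi_2\xi_3$ depends only on those classes. For the basis dual to the three cores it is a number $e_i\ne0$, which is $\pm1$ when $d$ is even.*

*Proof.* Drop the index $i$. Let $w\in\pi_p(S^p\vee S^1)$ be the attaching map of the top cell of $S^p\times S^1$. Choose a family of paths that differs from the constant family $\gamma$ by $w$. Since $\dim\Sigma+2<d$, a generic such family consists of embedded arcs.

For $i=1$ a framing exists by orientability. For $i=2$ the obstruction lies in $\pi_{d-3}SO(d-1)$. This group injects into $\pi_{d-3}SO(d)$, where the obstruction vanishes because $U^+$ is parallelizable.

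Let $DU^+$ be the double of $U^+$. Our family in one half and $\gamma$ in the other form a framed submanifold $\Lambda\cong\Sigma\times S^1$ of $\Sigma\times DU^+$. If $J$ is its exterior, then
$$T=J\cup(\Sigma\times D^2\times S^{d-2}),$$
and the last sphere factor is homologous to the third core.

The double of $\gamma$ is null-homotopic and $w$ is null-homologous, so $\Lambda$ is null-homologous. For $i=1$ it follows that $\Lambda\times\mathrm{pt}$ bounds in $J$. For $i=2$ it follows that some class $[\Lambda\times\mathrm{pt}]+b[\mathrm{pt}\times S^{d-2}]$, with $b\in\mathbb Z$, bounds in $J$. We arrange that $b=0$.

* If $d$ is even, this class has self-intersection $\pm2b$ in $\partial J$. Since it bounds in $J$, we get $b=0$.
* If $d$ is odd, pull the family back by a based degree-two map of $S$, which doubles $b$. Then change the framing by an element of $\pi_{d-2}SO(d-1)$. This can change $b$ by any even number, because $S^{d-1}$ has Euler characteristic $2$.

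The family now represents $ew$ with $e\in\{1,2\}$. Capping a chain in $J$ bounded by $\Lambda\times\mathrm{pt}$ with $\Sigma\times D^2\times\mathrm{pt}$ gives a cycle that meets $S^{d-2}$ once. So some $\xi_3\in H^{d-2}(T)$ takes the value $1$ on the third core.

Folding the double gives a map $J\to S^p\vee S^1$, which we may take to be constant on the sphere fibres of $\partial J$. It extends to a map $T\to S^p\times S^1$ by means of a map $\Sigma\times D^2\to S^p\times S^1$ of degree $\pm e$ on the top cell. Let $\xi_1,\xi_2$ be the pullbacks of the two generators. They restrict to the classes dual to the first two cores, and $\xi_1\xi_2$ is Poincaré dual to $\pm e[S^{d-2}]$. Hence $\int\xi_1\xi_2\xi_3=\pm e$ for every $\xi_3$ as above.

These classes show that $H^*(T)\to H^*(U)$ is onto. Multiplying by classes from $\Sigma$ gives the surjectivity in (a). Equivalently, $H_*(Y^0)\to H_*(T)$ is injective. Therefore
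$$\ker\big(H_*(\partial Y^0)\to H_*(Y^1)\big)\subset\ker\big(H_*(\partial Y^0)\to H_*(Y^0)\big).$$
By duality both kernels have half the total dimension of $H_*(\partial Y^0)$, so they are equal.

It remains to prove the independence in (b). Embed $U^+$ in the interior of a ball $B$. Every cycle in $Y^1$ is homologous in $\Sigma\times B$ to a cycle disjoint from $Y^1$. It is therefore homologous in $Y^1$ to a cycle in $\partial Y^1$. If $\xi_1$ vanishes on $Y^0$, it is Poincaré dual to a cycle in $Y^1$, and hence to one in $\partial Y^1\subset Y^0$. On $Y^0$ we have $\xi_2\xi_3=0$, since $U$ is homotopy equivalent to a wedge of spheres. So the triple product vanishes. ∎

### 5.2 The classes $\theta(n)$

Given $n\in\mathbb Z^3$, embed a theta graph with vertices $v_1,v_2$ in the interior of $\mathcal N$. Arrange that, for suitable lifts $\bar v_i\in\bar X$, its $j$-th edge lifts to a path from $t^{n_j}\bar v_1$ to $\bar v_2$.

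Replace the middle of each edge by a small Hopf link $S^1\sqcup S^{d-2}$, so that $v_1$ is joined to two circles and one $(d-2)$-sphere. The two resulting complexes have disjoint regular neighbourhoods $U_1$ and $U_2$. From now on, number the cores of both by the edges. Adding the spanning discs of the cores and thickening gives closed balls $B_i\subset\operatorname{int}\mathcal N$ with
$$U_i^+\subset\operatorname{int}B_i,\qquad v_1\notin B_2,\qquad v_2\notin B_1.$$

Put $Q_1^j=S\times Y_1^j$ and $Q_2^j=Y_2^j$. For $\varepsilon\in\{0,1\}^2$, let $E_\varepsilon\to S$ be obtained from $S\times X$ by replacing each $S\times U_i$ with $Q_i^{\varepsilon_i}$.

Gluing the $(d-1)$-handle back to $Y_i^1$ gives $\Sigma_i\times U_i^+$. So $E_{00},E_{10},E_{01}$ are trivial bundles, by trivializations that are the identity outside $\mathcal N$. The fibre of $E_{11}$ over the base point equals that of $E_{10}$, and is thus identified with $X$. Define
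$$\theta(n)\in\pi_{d-4}\mathrm{Diff}_\partial(\mathcal N)$$
to be the clutching class of $E_{11}$.

Extend the projection $S\times\partial U_i\to\partial U_i$ to a map $Q_i^1\to\operatorname{int}B_i$. Using the projection elsewhere, we obtain compatible maps $q\colon E_\varepsilon\to X$, in both types A and B. They preserve $\mathcal N$ and equal the projection outside it. Hence they induce the given $\Gamma$-covers and are homotopic to the identity on a fibre.

Let $P_\varepsilon=E_\varepsilon\times_SE_\varepsilon$. Let $O_i\subset P_\varepsilon$ be the open set of pairs with neither point in $Q_i^{\varepsilon_i}$; it does not depend on $\varepsilon_i$. Call a family of forms on the four $P_\varepsilon$ *compatible* if, for $i=1,2$, its restriction to $O_i$ does not depend on $\varepsilon_i$.

Enlarge the $Y_i^j$, and hence the $Q_i^j$, by small external collars. This does not change $T_i$. Whenever two indices differ only in $\varepsilon_i$, glue the corresponding spaces $P_\varepsilon$ along the pairs with neither point in the interior of the enlarged $Q_i^{\varepsilon_i}$. Call the result $\hat P$. Compatible families agree near the gluing loci, so they define forms on $\hat P$.

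The space $\hat P$ contains $T_1\times T_2$ and $T_2\times T_1$. With the induced orientations,
$$\sum_\varepsilon(-1)^{\varepsilon_1+\varepsilon_2}[P_\varepsilon]=[T_1\times T_2]+[T_2\times T_1].\tag{9}$$
Indeed, cut each $P_\varepsilon$ into nine pieces according to the positions of the two points. Unless one point lies in each surgery region, the piece is independent of some $\varepsilon_i$ and cancels.

**Lemma 5.2.** *There are compatible Thom forms $u_\varepsilon$ and compatible forms $\eta_\varepsilon\in A^{d-1}(P_\varepsilon;V)$ with $\delta\eta_\varepsilon=u_\varepsilon-q^*u_X$, such that:*

* *each $\eta_\varepsilon$ is a multiple of $c$ near the diagonal;*
* *$\eta_{00}=0$;*
* *$\eta_{10}$ is supported in $q^{-1}(B_1\times B_1)$, and $\eta_{01}$ in $q^{-1}(B_2\times B_2)$.*

*Proof.* Take $u_{00}=q^*u_X$.

*One surgery.* Suppose only the $i$-th surgery is performed. Write $P,U,B$ for $P_\varepsilon,U_i,B_i$. Choose a Thom form $u=\hat uc$ equal to $q^*u_X$ on $O_i$. Put $O'=P\setminus q^{-1}(B\times B)$ and $O=O_i\cup O'$. The form $\hat u-q^*\hat u_X$ vanishes on $O$. We claim that its class in $H^d(P,O)$ is zero.

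Since $q^{-1}(B)$ is a bundle of balls, $H_d(P,O')=0$. So $H_d(P,O)$ injects into
$$H_{d-1}(O,O')\cong H_{d-1}\big(S\times(X\setminus U,X\setminus B)^2\big).$$
By Alexander duality, $H_*(X\setminus U,X\setminus B)$ is spanned by the meridian spheres of the three cores. The displayed group is therefore spanned by classes $w\times m'$, where $w$ is $\mathrm{pt}\times m$ or $S\times m$, and $m,m'$ are meridians. Place $m$ and $m'$ in an external collar of $U$, with $m'$ farther out.

The cycle $w$ bounds in the union of $Q_i^0$ and the inner part of the collar. By Lemma 5.1(a), it also bounds a chain $D$ in the union of $Q_i^1$ and that part of the collar. The relative cycles $D\times m'$ span $H_d(P,O)$.

The form $\hat u$ vanishes on $D\times m'$, which misses the diagonal. The value of $q^*\hat u_X$ is, up to sign, the linking number of $q(w)$ and $m'$ in the ball $B$. This is zero, because $q(w)$ bounds away from $m'$. The claim follows.

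Thus $\hat u-q^*\hat u_X$ has a primitive $\hat\eta$ that vanishes on $O$. The section $c$ extends over a neighbourhood of $q^{-1}(B\times B)$. Put $\eta=\hat\eta c$.

*Both surgeries.* Compatibility prescribes $u_{11}$ and $\eta_{11}$ on $O_1\cup O_2$, which contains the diagonal. The complement consists of $Y_1^1\times Y_2^1$ and $Y_2^1\times Y_1^1$. Extend $u_{11}$ by zero and $\eta_{11}$ arbitrarily. The error
$$u_{11}-q^*u_X-\delta\eta_{11}$$
is closed and supported on these two products. Its class with support in the first lies in
$$H^*(T_1,Y_1^0)\otimes H^*(T_2,Y_2^0)\otimes V.$$
By Lemma 5.1(a), this group injects into $H^*(T_1\times T_2;V)$.

On $T_1\times T_2$ the error equals $-q^*u_X-\delta\eta$, where $\eta$ is the glued form. This is exact, because $q$ maps $T_1\times T_2$ into the contractible space $B_1\times B_2$. The second product is treated in the same way. We can therefore remove the error by changing $\eta_{11}$ by a form supported on the two products. ∎

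### 5.3 The surgery formula

**Proposition 5.3.** *The bundle $E_{11}$ has a normalized propagator $\omega$ such that*
$$z_F(E_{11},\omega)=\pm6e_1e_2\,F[n]$$
*for every admissible $F$. The sign does not depend on $F$.*

*Proof.* Put $\omega_\varepsilon=\eta_\varepsilon$ in type A and $\omega_\varepsilon=\eta_\varepsilon+q^*\omega_X$ in type B. These are compatible normalized propagators. The three trivial bundles have $z_F=0$, so (9) gives
$$z_F(E_{11},\omega_{11})=\int_{T_1\times T_2}\Psi+\int_{T_2\times T_1}\Psi.$$

*Removing the correction term.* Trivialize $V$ over $B_1\times B_2$ using $\bar v_1,\bar v_2$. Choose a primitive $\beta$ of $u_X$ there; in type B take $\beta=\omega_X$. Then $\Omega=\eta+q^*\beta$ is a closed form on $T_1\times T_2$.

In type B we have $\Psi=F(\Omega,\Omega,\Omega)$. In type A, substituting $\omega=\Omega-q^*\beta$ gives
$$\Psi=F(\Omega,\Omega,\Omega)+(q^*\rho_2)(\Omega,\Omega)+(q^*\rho_1)(\Omega)+q^*\rho_0,$$
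where
$$\rho_2=3\mu-3F(\beta,\cdot,\cdot),\quad\rho_1=3F(\beta,\beta,\cdot)-6\mu(\beta,\cdot),\quad\rho_0=3\mu(\beta,\beta)-F(\beta,\beta,\beta).$$
By (4), each $\rho_j$ is closed. It is then exact, since it has positive degree and $B_1\times B_2$ is contractible. So in both types
$$\int_{T_1\times T_2}\Psi=\int_{T_1\times T_2}F(\Omega,\Omega,\Omega).$$

*The class of $\Omega$.* On $\{v_1\}\times T_2$ we have $\eta=0$ by Lemma 5.2. Moreover $\beta$ is closed, hence exact, on $\{v_1\}\times B_2$. So $[\Omega]$ has no Künneth component in $H^0(T_1)\otimes H^{d-1}(T_2;V)$.

On $Y_1^0\times Y_2^0$, the form $\Omega$ is the pullback of $\beta|_{U_1\times U_2}$. By Stokes' theorem, the value of $\beta$ on a product of two cores counts the intersections of the spanning disc of the first with the second, weighted by $c$. This is zero for cores on different edges, and $\pm t^{n_j}$ for the two cores on the $j$-th edge.

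Choose $a_j\in H^*(T_1)$ extending the basis dual to the cores of $U_1$, and write
$$[\Omega]=\sum_{j=1}^3a_j\times\xi_j+\sum_l\zeta_l\times\xi'_l,\qquad\zeta_l|_{U_1}=0.$$
Then $\xi_j$ restricts on $Y_2^0$ to $\pm t^{n_j}b_j$, where $b_j\in H^*(U_2)$ is dual to the $j$-th core.

By Lemma 5.1(b), the $\zeta_l$ do not contribute to the integral. The degrees of the $a_j$ are $1,1,d-2$, so a triple product of degree $d$ with a repeated index is zero. Applying Lemma 5.1(b) to both factors gives
$$\int_{T_1\times T_2}F(\Omega,\Omega,\Omega)=\pm6e_1\int_{T_2}F(\xi_1,\xi_2,\xi_3)=\pm6e_1e_2F(t^{n_1},t^{n_2},t^{n_3}).$$

*The other component.* Pull the computation on $T_2\times T_1$ back to $T_1\times T_2$ by interchanging the two points. This has three effects:

* it multiplies the orientation of each $P_\varepsilon$ by $(-1)^d$;
* it multiplies the Thom class, and hence each of the three linking numbers, by $(-1)^d$;
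* it replaces each $t^{n_j}$ by $t^{-n_j}$.

The total sign is $(-1)^{4d}=1$. So the second integral is $\pm6e_1e_2F(t^{-n_1},t^{-n_2},t^{-n_3})$, with the same sign as the first. ∎

## 6. Proofs of the main results

Write $\kappa(n)=\pm6e_1e_2\ne0$ for the constant in Proposition 5.3.

**Proof of Theorem 1.** Suppose $H_1(H;\mathbb Q)$ is finite-dimensional. Let $\tilde H$ be the preimage of $H$ in $\pi_0G$. The kernel of $\tilde H\to H$ is abelian of finite rank, so $H_1(\tilde H;\mathbb Q)$ is finite-dimensional too. Hence the span $\mathcal S$ of $a(\tilde H)$ is finite-dimensional, and
$$\int_XF(c,s,s')=0\qquad(s,s'\in\mathcal S)\tag{10}$$
imposes only finitely many linear conditions on $F$.

Let $F$ be admissible and satisfy (10). Suppose that $\sum_nm_n\theta(n)=0$ in $H_1(\tilde H;\mathbb Z)$, where the sum is finite and nonempty. The corresponding product is a product of commutators in $\tilde H$. So there is a bundle over a connected oriented surface, with monodromy in $\tilde H$, whose boundary consists of $m_n$ signed copies of the bundle $E_{11}$ for each $n$. Lemma 4.1(b) and Proposition 5.3 give
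$$\sum_nm_n\kappa(n)F[n]=0.\tag{11}$$
Thus $\theta(n)\mapsto\kappa(n)F[n]$ defines a linear functional on the span of the $\theta(n)$ in $H_1(\tilde H;\mathbb Q)$.

It follows that the functions $n\mapsto F[n]$, for $F$ satisfying (10), form a finite-dimensional space. Since (10) has finite codimension, this contradicts Lemma 3.1.

For the last assertion, take $H$ to be $\pi_0\mathrm{Homeo}_0(X)$ or the image of $\pi_0\mathrm{Diff}_0(X)$. ∎

**Proof of Theorem 2.** A relation $\sum_n m_n\theta(n)=0$ in $\pi_{d-4}\mathrm{Homeo}(X)$ also holds in $\pi_{d-4}G$. It gives a bundle $E$ over a $(d-2)$-sphere with holes, whose boundary consists of signed copies of the bundles $E_{11}$.

The base is homotopy equivalent to the wedge of all but one of its boundary spheres. For each boundary bundle, the map $q$ shows that restriction to a fibre is onto in cohomology with coefficients in $\bar V$. By Mayer–Vietoris, $H^*(E;\bar V)\to H^*(\partial E;\bar V)$ is injective. Lemma 4.1(a) now gives (11) for every admissible $F$. By Lemma 3.1, the $\theta(n)$ span an infinite-dimensional space. ∎

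**Proof of Theorem 3.** We first show that $V_0=\mathbb Qc$ is allowed. The group $H_3(X)$ is generated by $M$. A nowhere-zero vector field gives a fixed-point-free map $f\colon M\to M$ close to the identity. The 3-cycles
$$\{((y,0),(f(y),s)):y\in M\}\subset X\times X,\qquad s\in\mathbb R/\mathbb Z,$$
avoid the diagonal, so $\omega_X$ is closed near them. Let $L\in V$ be its integral over the cycle with $s=0$. Moving $s$ once around the circle gives $tL=L$, so $L=0$. This cycle is homologous to $M$ in a tubular neighbourhood of the diagonal. Hence the class of $\omega_X$ in $H^3(X;V/\mathbb Qc)$ vanishes.

In type B nothing changes if $F$ takes values in a rational vector space. Take $F(f_1,f_2,f_3)=\det(f_i(x_j))$, which satisfies (2).

Since $H^2(X)=0$, the Wang sequence gives $\alpha=0$ for every bundle over $S^1$. So every such bundle has a normalized propagator. The hypothesis of Lemma 4.1(b) also always holds. Applying that lemma to an annulus and to a pair of pants shows that $z_F$ is a well-defined homomorphism on $\pi_0G$.

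A deck transformation gives the product bundle with the product local system $V$, so its invariant is zero. Thus $z_F$ descends to a homomorphism $Z_\Theta$ on $\mathcal T(X)$. Proposition 5.3 gives the stated formula.

Monomials on the torus $x_1x_2x_3=1$ are indexed by $\mathbb Z^3/\mathbb Z(1,1,1)$. For $p\ge3$, the orbits of $(0,1,p)$ under permutations and negation are free and pairwise distinct. So the values $Z_\Theta(\theta(0,1,p))$ are nonzero and involve disjoint sets of monomials. ∎

**Proof of Corollary 4.** (1) In both cases $\mathcal T(X)$ has finite index in $\pi_0\mathrm{Homeo}(X)$, and its preimage has finite index in $\pi_0\mathrm{Diff}(X)$. By Theorem 1, neither subgroup is finitely generated.

(2) By Davis's reflection group trick [D], $X'$ is a codimension-zero submanifold and a retract of a closed aspherical smooth 4-manifold $X$. Passing to the orientation cover, we may assume that $X$ is oriented. Choose $\mathcal N\subset X'$ with homotopically nontrivial core. Extension by the identity maps the group in question onto a subgroup $H$ to which Theorem 1 applies. ∎

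**Remark (Watanabe's classes).** Sections 5.2 and 5.3 use only Lemma 5.1 and the fact that each model is the exterior of a family of framed string links in a ball. Watanabe's Borromean models are such exteriors. For them, the surjectivity in Lemma 5.1(a) is supplied by his spanning submanifolds $S(\tilde a^i_\ell)$, and $e_i=\pm1$ is their triple intersection number [W, §§6.2–6.3]. The remaining assertions of the lemma follow as in its proof. So Theorem 3 also applies to his classes $\Theta(1,t,t^p)$, $p\geq3$, on $\Sigma(2,3,5)\times S^1$. They are independent up to topological isotopy.
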